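\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\op}{{\rm op}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Stationary states of boundary driven exclusion processes]
{Likelihood ratio, fluctuations and entropy of the stationary state in
boundary driven exclusion processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60K35, 82C22}

\keywords{Nonequilibrium stationary states, exclusion process,
fluctuations, contiguity, Gibbs--Shannon entropy}

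\begin{abstract}
In dimension $d\le3$ we approximate in $L^2$, by a Gaussian likelihood
ratio, the density of the stationary state of the boundary driven
symmetric exclusion process with respect to local equilibrium. This
yields a strong form of the stationary central limit theorem and the
entropy formula predicted by Derrida, Lebowitz and Speer.
\end{abstract}


\maketitle

\section{Introduction}
\label{sec1}

A lattice gas placed between two reservoirs at different densities
reaches a stationary state which is locally in equilibrium, but which
carries weak correlations at macroscopic distances. Spohn \cite{s}
computed these correlations for the symmetric simple exclusion process,
and Landim, Milan\'es and Olla \cite{lmo} proved the corresponding
central limit theorem.

In this model the contents of neighboring sites of a slab of width $N$
are exchanged at rate one, and the sites on the two faces are refreshed
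by reservoirs of densities $\alpha$ and $\beta$. Under the stationary
state $\mu^N$ the mean occupation is given by the linear profile
$\bar\rho$ joining $\alpha$ to $\beta$. The main theorem of \cite{lmo}
states that, for $d=1$, the field
$Y^N=N^{-d/2}\sum_x\{\eta(x)-\bar\rho(x/N)\}\delta_{x/N}$ converges in
law, in the Sobolev spaces $\mc H_{-k}$ with $k>5/2$, to the centered
Gaussian field with covariance
\begin{equation}
\label{cov}
\chi(\bar\rho)\;-\;(\beta-\alpha)^2(-\Delta)^{-1}\;,\qquad
\chi(\rho)=\rho(1-\rho)\;.
\end{equation}

That theorem tests $\mu^N$ on slowly varying linear statistics. We show
here that, in dimension $d\le3$, the Gaussian field accounts for the
whole difference between $\mu^N$ and the product measure $\nu^N$ with
the same marginals. Let $\xi_x$ be the occupation variables, centered
and normalized, and let $I-K_N$ be their covariance matrix under
$\mu^N$. We prove that
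\begin{equation}
\label{intro1}
\frac{d\mu^N}{d\nu^N}\;=\;\sum_{\mf m}\prod_{\{x,y\}\in\mf m}
\big\{-K_N(x,y)\,\xi_x\xi_y\big\}\;+\;o(1)
\quad\text{in } L^2(\nu^N)\;,
\end{equation}
where $\mf m$ runs over the families of disjoint pairs of sites. The sum
is the multilinear part of the Hermite expansion of a Gaussian
likelihood ratio. We do not assume that $\beta-\alpha$ is small. In
dimension one all $0\le\alpha<\beta\le1$ are allowed, and the error is
exactly of order $N^{-1/2}$.

It follows that $\mu^N$ and $\nu^N$ are mutually contiguous. Every limit
theorem which holds under $\nu^N$ jointly with $Y^N$, however
microscopic the observable, can be transferred to $\mu^N$; the main
theorem of \cite{lmo} is the simplest instance. It also follows that the
Gibbs--Shannon entropies satisfy
\begin{equation}
\label{intro2}
S(\mu^N)\;=\;S(\nu^N)\;+\;\tfrac12\log\det(I-K_N)\;+\;o(1)\;,
\end{equation}
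and the determinant has a finite, nonzero limit. Bahadoran \cite{bah}
proved that the two entropies agree to leading order. Formula
\eqref{intro2} was put forward for $d=1$ by Derrida, Lebowitz and Speer
\cite{dls}, on the basis of numerical evidence and of a formal expansion
whose remainder is assumed to vanish \cite[(6.11)]{dls}. We know of no
earlier proof. The restriction on the dimension cannot be removed: we
show that $S(\nu^N)-S(\mu^N)$ diverges for $d\ge4$.

The theorem of \cite{lmo} has been extended to slow reservoirs
\cite{fgn,gjmn}, to Lipschitz domains \cite{dps} and to a model with two
conserved quantities \cite{dc}. Rates of convergence for the dynamical
fluctuations on the torus are given in \cite{gk}. These results concern
the law of the field. For the measure itself, the method of Jara and
Menezes \cite{jm} gives bounds on the relative entropy with respect to
local equilibrium of order $1$, $\log N$ and $N$ in dimensions $1$, $2$
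and $3$; see \cite{gjmm} for a stationary version and \cite{ls} for
weaker bounds valid for speed change models. For our model,
\eqref{intro2} shows that this relative entropy converges in all three
dimensions. The work closest to ours is that of Bodineau and Dagallier
\cite{bd}, where the idea of correcting the product measure by the two
point function is already exploited. In dimension one, and for reservoir
densities close to each other, they approximate $\mu^N$ by a discrete
Gaussian measure with relative entropy $O(N^{-1/2})$, hence within
$O(N^{-1/4})$ in total variation. Their method does not need the
equations for the correlations to be closed, while ours does.

The coefficients of $d\mu^N/d\nu^N$ in the product basis are the
correlation functions of all orders, and we must estimate them all at
once. We first divide their generating function by its Gaussian part.
The quotient solves an explicit equation with small coefficients, which
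controls the correlations of order at most $N^{2d/5}$. For higher orders
we show that the generator is coercive, through an $L^2$ version of the
flow argument of \cite{jm}. Coercivity starts at orders $1$, $\log N$
and $N$ for $d=1,2,3$, so the two ranges overlap. Reservoirs of density
$0$ or $1$ require a different argument. It rests on a representation of
the one-dimensional stationary state by random permutations
\cite{cw,fe} and on an inequality of Han and Niles-Weed \cite{hn}.

\section{Notation and results}
\label{sec2}

For $N\ge4$, let $\bb T_N$ be the discrete torus with $N$ points,
$\bb G_N=\bb Z\times\bb T_N^{d-1}$ and
$\Lambda_N=\{1,\dots,N-1\}\times\bb T_N^{d-1}$. A \emph{bond} is a pair
$b=(x,y)$ of sites of $\bb G_N$ such that $y-x$ is one of the $d$
coordinate vectors. We write $x\sim y$ for neighbors.

Fix a nonempty set $\Lambda\subset\Lambda_N$, and call a bond
\emph{inner} if both its ends lie in $\Lambda$. Let
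$\rho:\bb G_N\to[0,1]$ be harmonic in $\Lambda$, that is,
$\sum_{y\sim x}(\rho_y-\rho_x)=0$ for $x\in\Lambda$. We consider the
Markov process on $\{0,1\}^\Lambda$ with generator
\begin{align*}
(L_NU)(\eta)\;&=\;\sum_{b\text{ inner}}\{U(\sigma^b\eta)-U(\eta)\}\\
&+\;\sum_{x\in\Lambda}\ \sum_{y\notin\Lambda,\,y\sim x}
\big\{\rho_y[1-\eta(x)]+(1-\rho_y)\eta(x)\big\}
\{U(\sigma^x\eta)-U(\eta)\}\;.
\end{align*}
Here $\sigma^b$ exchanges the variables at the two ends of $b$ and
$\sigma^x$ flips $\eta(x)$. We work under one of two assumptions.

\begin{itemize}
\item[(S)] \emph{The slab.} $\Lambda=\Lambda_N$ and
$\rho_x=\bar\rho(x/N)$, where $\bar\rho(u)=\alpha+(\beta-\alpha)u_1$ for
$0\le u_1\le1$, extended by constants. We require $0\le\alpha<\beta\le1$
if $d=1$, and $0<\alpha<\beta<1$ if $d\ge2$.
\item[(G)] \emph{General domains.} $\Lambda$ is arbitrary and, for some
fixed $\kappa>0$, we have $\kappa\le\rho\le1-\kappa$ and
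$|\rho_y-\rho_x|\le(\kappa N)^{-1}$ for all $x\sim y$.
\end{itemize}

The first is the model of \cite{lmo}; we leave out $\alpha=\beta$, for
which the stationary state is product. If $0<\alpha<\beta<1$, then (S)
is a special case of (G). Constants $C,c>0$ may change from line to line.
They depend only on $d$ and on $\kappa$, or on $d,\alpha,\beta$.

Let $\mu^N$ be the unique stationary measure. Since $\rho$ is harmonic,
$E_{\mu^N}[\eta(x)]=\rho_x$. Let $\nu^N$ be the product measure with
these marginals, and set
\[
f_N=\frac{d\mu^N}{d\nu^N}\;,\qquad \chi_x=\chi(\rho_x)\;,\qquad
\xi_x=\frac{\eta(x)-\rho_x}{\sqrt{\chi_x}}\;,\qquad
\xi_A=\prod_{x\in A}\xi_x\;.
\]
The $\xi_A$, $A\subset\Lambda$, form an orthonormal basis of
$L^2(\nu^N)$, and $f_N=\sum_AE_{\mu^N}[\xi_A]\,\xi_A$. Define
$K_N(x,x)=0$, $K_N(x,y)=-E_{\mu^N}[\xi_x\xi_y]$ for $x\ne y$, and
\begin{equation*}
W_N\;=\;\sum_{\mf m}\prod_{\{x,y\}\in\mf m}
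\big\{-K_N(x,y)\,\xi_x\xi_y\big\}\;.
\end{equation*}
The sum is over all families of disjoint pairs of sites of $\Lambda$,
the empty family contributing $1$. Let $g_N=N$ if $d=1$, $g_N=\log N$ if
$d=2$, and $g_N=1$ if $d\ge3$. Put
\[
m_N=g_NN^{d-2}\;,\qquad \varepsilon_N=g_NN^{d/2-2}\;.
\]
Thus $\varepsilon_N=N^{-1/2}$ for $d=1,3$ and
$\varepsilon_N=N^{-1}\log N$ for $d=2$.

\begin{theorem}
\label{t1}
Let $d\le3$ and assume {\rm(S)} or {\rm(G)}. Then
\[
\|f_N-W_N\|_{L^2(\nu^N)}\;\le\;C\,\varepsilon_N\;.
\]
Under {\rm(S)} with $d=1$, the constant does not depend on
$\alpha,\beta$, and the left hand side is at least $cN^{-1/2}$ for large
$N$.
\end{theorem}

To pass to the limit, assume (S). Let $\Omega=(0,1)\times\bb T^{d-1}$,
with $\bb T=\bb R/\bb Z$, and let $\Delta$ be the Dirichlet Laplacian on
$\Omega$. Denote by $\mc H_k$ the domain of $(-\Delta)^{k/2}$ and by
$\mc H_{-k}$ its dual. For $k>d/2$ the field
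\[
Y^N(H)\;=\;N^{-d/2}\sum_{x\in\Lambda_N}H(x/N)\{\eta(x)-\rho_x\}
\]
belongs to $\mc H_{-k}$. Let $q$ and $q_0$ be the centered Gaussian
measures on $\mc H_{-k}$ with covariances \eqref{cov} and
$\chi(\bar\rho)$, respectively, and let
\[
K\;=\;(\beta-\alpha)^2\,\chi(\bar\rho)^{-1/2}(-\Delta)^{-1}
\chi(\bar\rho)^{-1/2}\;.
\]
For $d\le3$ this is a Hilbert--Schmidt operator on $L^2(\Omega)$, and we
shall see that its norm is less than one. By the Feldman--H\'ajek
theorem, $q$ and $q_0$ are then equivalent. We write $F=dq/dq_0$.

\begin{theorem}
\label{t2}
Let $d\le3$, $k>d/2$, and assume {\rm(S)}.
\begin{itemize}
\item[(a)] Under $\nu^N$, the pair $(Y^N,f_N)$ converges in law in
$\mc H_{-k}\times\bb R$ to $(Y,F(Y))$, where $Y$ has law $q_0$. For any
events $A_N$, $\mu^N(A_N)\to0$ if and only if $\nu^N(A_N)\to0$.
\item[(b)] Let $Z_N$ be functions of $\eta$ with values in a Polish
space, and suppose that $(Y^N,Z_N)$ converges in law to $(Y,Z)$ under
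$\nu^N$. Then, for every bounded continuous $\Psi$,
\[
\lim_{N\to\infty}E_{\mu^N}[\Psi(Y^N,Z_N)]\;=\;E[F(Y)\Psi(Y,Z)]\;.
\]
In particular, the law of $Y^N$ under $\mu^N$ converges to $q$.
\end{itemize}
\end{theorem}

Let $S(\mu)=-\sum_\eta\mu(\eta)\log\mu(\eta)$. As $\log\nu^N$ is an
affine function of $\eta$, the difference $S(\nu^N)-S(\mu^N)$ equals the
relative entropy $E_{\nu^N}[f_N\log f_N]$. Recall that
$\det_2(I-K)=\prod_j(1-\lambda_j)e^{\lambda_j}$, where the $\lambda_j$
are the eigenvalues of $K$.

\begin{theorem}
\label{t3}
Let $d\le3$. Then \eqref{intro2} holds under {\rm(S)} or {\rm(G)}. Under
{\rm(S)}, moreover, $\|\mu^N-\nu^N\|_{TV}\to\|q-q_0\|_{TV}\in(0,1)$ and
\[
\lim_{N\to\infty}\{S(\mu^N)-S(\nu^N)\}\;=\;
\tfrac12\log{\det}_2(I-K)\;.
\]
For $d=1$, $\alpha=0$, $\beta=1$ this limit equals
$\frac12+\frac12\log\{-\pi^{-1}\cos(\pi\sqrt5/2)\}\approx-0.1076$.
\end{theorem}

\begin{proposition}
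\label{p4}
Assume {\rm(S)}. For large $N$, $S(\nu^N)-S(\mu^N)$ is at least
$c\log N$ if $d=4$, and at least $cN^{d-4}$ if $d\ge5$.
\end{proposition}

Section \ref{sec3} derives Theorems \ref{t2} and \ref{t3} from Theorem
\ref{t1} and proves Proposition \ref{p4}. Theorem \ref{t1} is proved in
Sections \ref{sec4} and \ref{sec5} under (G), and in Section \ref{sec6}
under (S) with $d=1$. The estimates on the two point function are
collected in Section \ref{sec7}.

\begin{remark}
The variables $Z_N$ need not be functions of the density field. For
instance, in dimension one $N^{-1/2}\sum_x\xi_x\xi_{x+1}$ is
asymptotically standard normal and independent of $Y^N$ under $\nu^N$,
and therefore also under $\mu^N$. The range $k>d/2$ is optimal, since $q$
does not charge $\mc H_{-d/2}$.
\end{remark}

\begin{remark}
In dimensions $2$ and $3$ we do not treat reservoirs of density $0$ or
$1$, and we do not claim that the rate $\varepsilon_N$ is optimal. Our
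boundary rates are those of \cite{lmo}. They correspond to $a=b=1$ in
\cite{dls}, where other rates are also considered.
\end{remark}

\section{Fluctuations and entropy}
\label{sec3}

Let $d\le3$. We denote by $\|\cdot\|_\op$ and $\|\cdot\|_\HS$ the
operator and Hilbert--Schmidt norms, and by $U^{(n)}$ the component of
degree $n$ of $U$, in the basis $\xi_A$ or in the Hermite basis. It is
shown in Section \ref{sec7} that, under (S) or (G),
\begin{equation}
\label{Kb}
\|K_N\|_\op\le\theta<1\;,\qquad
\max_x\sum_yK_N(x,y)^2\le CN^{-d}\;,
\end{equation}
with $\theta$ independent of $N$. In particular $\|K_N\|_\HS\le C$.

Let $G=(G_x)_{x\in\Lambda}$ be a standard Gaussian vector, and let $F_N$
be the density, with respect to the law of $G$, of the centered Gaussian
law with covariance $I-K_N$. Write $W_N(G)$ for the polynomial $W_N$
evaluated at $G$. The \emph{influence} of $x$ on $\sum_Ac_A\xi_A$ is
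$\sum_{A\ni x}c_A^2$. The next lemma uses only \eqref{Kb}.

\begin{lemma}
\label{l31}
There is $\lambda<1$ such that, for all $N$ and $n$,
\begin{equation}
\label{Wb}
\|W_N^{(n)}\|\;\le\;\|F_N^{(n)}\|\;\le\;C\lambda^n
\end{equation}
in the respective $L^2$ norms. The influences on $W_N^{(n)}$ are at most
$C_nN^{-d}$, and $F_N(G)-W_N(G)\to0$ in $L^2$.
\end{lemma}

\begin{proof}
We have $E[F_N(G)e^{\<t,G\>-|t|^2/2}]=e^{-\<t,K_Nt\>/2}$. Hence the
expansion of $F_N$ is obtained from the Taylor series of
$e^{-\<t,K_Nt\>/2}$ on replacing each power $t_x^j$ by the monic Hermite
polynomial of degree $j$ in $G_x$. Its multilinear terms add up to
$W_N(G)$, which gives the first inequality. Diagonalizing $K_N$, we find
\[
\sum_nr^n\|F_N^{(n)}\|^2\;=\;\det(I-r^2K_N^2)^{-1/2}\;,
\qquad 1<r<1/\theta\;.
\]
For fixed $r$ this is bounded by \eqref{Kb}, and \eqref{Wb} follows.

The odd components of $F_N$ vanish. Up to a factor depending on $j$,
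$F_N^{(2j)}$ is the multiple Wiener integral of the tensor
$\prod_{i\le j}K_N(x_{2i-1},x_{2i})$. Restrict this tensor either to the
tuples which contain a given site, or to the tuples with a repeated
entry. By \eqref{Kb}, and because $K_N$ vanishes on the diagonal, both
restrictions have squared norm at most $C_jN^{-d}$. The first bounds the
influences. The second bounds $\|F_N^{(2j)}(G)-W_N^{(2j)}(G)\|^2$, and
\eqref{Wb} allows us to sum over $j$.
\end{proof}

We use the invariance principle of \cite[Theorems 2.1 and 3.18]{moo} in
the following form. Let the $X_x$ be independent, with mean zero,
variance one and uniformly bounded third absolute moments. Let $R_N$ be
multilinear polynomials of bounded degree and bounded $L^2$ norm, whose
largest influence tends to zero. Then $Ee^{iR_N(X)}-Ee^{iR_N(G)}\to0$.

\begin{proposition}
\label{p32}
Let $s\in\bb R$ and let $h_N:\Lambda\to\bb R$ satisfy
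$\max|h_N|=O(N^{-d/2})$. Then
\[
E_{\nu^N}\exp i\Big\{sf_N+\sum_xh_N(x)\xi_x\Big\}\;-\;
E\exp i\Big\{sF_N(G)+\sum_xh_N(x)G_x\Big\}\;\longrightarrow\;0\;.
\]
\end{proposition}

\begin{proof}
By Theorem \ref{t1} and Lemma \ref{l31}, we may replace $f_N$ and $F_N$
by $\sum_{j\le n}W_N^{(j)}$ at a cost $C|s|\lambda^n+o(1)$. The
resulting exponent has influences $O(N^{-d})$. Under (G) the $\xi_x$ are
uniformly bounded, and the invariance principle applies. Under (S) with
$d=1$, we first delete the monomials containing a site within distance
$\epsilon N$ of the boundary. This costs $O(\epsilon^{1/2})$ for fixed
$n$, and the remaining variables are bounded. Let $N\to\infty$,
$\epsilon\to0$ and $n\to\infty$, in this order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Associate to $x\in\Lambda_N$ the cell $B_x=N^{-1}(x+[0,1)^d)$. Let
$\tilde K_N$ be the operator on $L^2(\Omega)$ with kernel $N^dK_N(x,y)$
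on $B_x\times B_y$ and zero elsewhere. By Lemma \ref{l73},
$\|\tilde K_N-K\|_\HS\to0$. In particular $\|K\|_\op\le\theta$.

Let $\mc W$ be a white noise on $\Omega$. Take $G_x=N^{d/2}\mc W(B_x)$
and $Y=\chi(\bar\rho)^{1/2}\mc W$, so that $Y$ has law $q_0$. Then
$F_N^{(2j)}(G)$ is the multiple Wiener integral of
$(-1/2)^j\tilde K_N^{\otimes j}/j!$, which converges in $L^2$. By
\eqref{Wb}, $F_N(G)$ converges in $L^2$ to a nonnegative function of
$\mc W$, or equivalently of $Y$. Under the weight $F_N(G)$ the field
$\mc W$ is centered Gaussian with covariance $I-\tilde K_N$. Under the
limit weight it is therefore centered Gaussian with covariance $I-K$.
This identifies the limit as $F(Y)$.

Apply Proposition \ref{p32} with $h_N(x)=N^{-d/2}\sqrt{\chi_x}H(x/N)$.
We obtain the convergence of the finite dimensional distributions of
$(Y^N,f_N)$. The trigonometric eigenfunctions of $\Delta$ are uniformly
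bounded, so $E_{\nu^N}\|Y^N\|_{-k'}^2$ is bounded for every $k'>d/2$. As
$\mc H_{-k'}$ embeds compactly in $\mc H_{-k}$ when $k'<k$, the pair is
tight. Mutual contiguity follows because $f_N$ is bounded in
$L^2(\nu^N)$ and $F(Y)>0$ almost surely. This proves (a).

In (b), the triple $(Y^N,Z_N,f_N)$ is tight under $\nu^N$, and by (a)
its only limit point is $(Y,Z,F(Y))$. It remains to use the uniform
integrability of $f_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
The variables $f_N$ and $F_N(G)$ are bounded in $L^2$. By Proposition
\ref{p32}, along any subsequence where one converges in law, the other
has the same limit. Thus $E_{\nu^N}\Psi(f_N)-E\Psi(F_N(G))\to0$ for
every continuous $\Psi$ with $\Psi(t)=o(t^2)$ at infinity. Since $K_N$
has trace zero, $E[F_N\log F_N]=-\frac12\log\det(I-K_N)$, which proves
\eqref{intro2}.

Under (S), the choice $\Psi(t)=|t-1|/2$ gives the limit of the total
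variation distance. As observed in \cite[Section 4]{dls},
$\det(I-K_N)=\det_2(I-\tilde K_N)$ converges to $\det_2(I-K)$, because
$\det_2$ is continuous in the Hilbert--Schmidt norm.

Let $d=1$, $\alpha=0$, $\beta=1$, and let $P_j$ be the Legendre
polynomials. The functions $y_j(u)=u(1-u)P_j'(2u-1)$, $j\ge1$, solve
$-u(1-u)y_j''=j(j+1)y_j$. Hence the $y_j/\sqrt\chi$ are a complete system
of eigenfunctions of $K$, with eigenvalues $1/j(j+1)$, whose sum is $1$.
With $a=(1+\sqrt5)/2$,
\[
\prod_{j\ge1}\Big(1-\frac1{j(j+1)}\Big)
=\prod_{j\ge1}\frac{(j+a)(j+1-a)}{j(j+1)}
=\frac1{\Gamma(1+a)\Gamma(2-a)}=-\frac{\sin\pi a}{\pi}\;,
\]
which gives the stated value.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p4}]
Let $V=-\sum_{x,y}K_N(x,y)\xi_x\xi_y$, so that
$E_{\mu^N}V=\|K_N\|_\HS^2$. Under $\nu^N$ the $\xi_x$ are independent,
centered and bounded. The matrix $K_N$ has zero diagonal, and
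$\|K_N\|_\op\le1$ by Proposition \ref{p72}. The exponential form of the
Hanson--Wright inequality \cite[proof of Theorem 1.1]{rv} then gives
$\log E_{\nu^N}e^{tV}\le Ct^2\|K_N\|_\HS^2$ for $0\le t\le c$. By the
entropy inequality, $S(\nu^N)-S(\mu^N)\ge(t-Ct^2)\|K_N\|_\HS^2$. Take
$t$ small and apply Lemma \ref{l73}.
\end{proof}

\section{Correlations of low order}
\label{sec4}

Let $\mc A$ be the commutative algebra generated by variables $z_x$,
$x\in\Lambda$, subject to $z_x^2=0$. We put $z_x=0$ for
$x\notin\Lambda$, and declare the monomials $z^A=\prod_{x\in A}z_x$
orthonormal. We identify $L^2(\nu^N)$ with $\mc A$ through the linear
isometry $\xi_A\mapsto z^A$. In this section all products are taken in
$\mc A$. By Schwarz inequality,
\begin{equation}
\label{prod}
\|U^{(j)}V^{(k)}\|^2\;\le\;\tbinom{j+k}{k}\,
\|U^{(j)}\|^2\,\|V^{(k)}\|^2\;.
\end{equation}
For every $t>0$, $\binom{j+k}k\le(1+t)^j(1+1/t)^k$. Taking $t$ small, we
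deduce from \eqref{Wb} that there are constants
$\lambda_1\in(\lambda,1)$ and $R$ such that
\begin{equation}
\label{undress}
\|W_N^{(n-k)}V^{(k)}\|\;\le\;C\lambda_1^nR^k\|V^{(k)}\|\;,
\qquad 0\le k\le n\;.
\end{equation}

Let $a_x$ be the adjoint of the multiplication by $z_x$, and
\[
\mc N(U)=\sum_x\|a_xU\|^2=\sum_nn\|U^{(n)}\|^2\;.
\]
Given a bond $b=(x,y)$, write $U=U_0+z_xU_x+z_yU_y+z_xz_yU_{xy}$, with
coefficients free of $z_x,z_y$. A coefficient is zero by convention if
one of its indices lies outside $\Lambda$. Set
\[
\zeta_b=z_x-z_y\;,\quad \delta_b=\rho_y-\rho_x\;,\quad
\partial_bU=U_x-U_y\;,\quad \tau_bU=U-\zeta_b\partial_bU\;.
\]
If $b$ is inner, $\tau_b$ exchanges $z_x$ and $z_y$. Otherwise it sets
them equal to zero. In both cases it is an algebra homomorphism. The
operator $\mf D=\sum_b(1-\tau_b)=\sum_b\zeta_b\partial_b$ preserves the
degree. Its matrix is symmetric, with nonpositive off-diagonal entries,
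and its quadratic form is
\[
\mc E(U)\;=\;\<U,\mf DU\>\;=\;\sum_b\|\partial_bU\|^2\;.
\]

\begin{lemma}
\label{l41}
Let $U\in\mc A$.
\begin{itemize}
\item[(a)] $\big|\,\|a_xU\|-\|a_yU\|\,\big|\le\|\partial_bU\|$ for every
bond $b=(x,y)$, and $\mc N(U)\le N^2\mc E(U)$.
\item[(b)] For every matrix $h=(h_b(w))$,
\[
\sum_b\Big\|\sum_wh_b(w)z_wU\Big\|^2\;\le\;
\|h\|_\HS^2\|U\|^2+\|h\|_\op^2\,\mc N(U)\;.
\]
\item[(c)] If $U$ is homogeneous of degree $n$, then
$\sum_{(x,y)\text{ \rm inner}}\|a_xa_yU\|^2\le Cng_N\mc E(U)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\|a_xU\|^2=\|U_x\|^2+\|U_{xy}\|^2$, and likewise for $y$. This
gives the first claim in (a). The second follows by summing along lines
in the first direction, starting from $x_1=0$ where $a_xU=0$.

For (b), note that $a_w$ commutes with $z_{w'}$ if $w\ne w'$, and that
$a_wz_w-z_wa_w\le1$. Hence
$\|\sum_wh_b(w)z_wU\|^2\le\|h_b\|^2\|U\|^2+\|\sum_wh_b(w)a_wU\|^2$. Now
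use that, for any vectors $V_w$ in a Hilbert space,
\begin{equation}
\label{vec}
\sum_b\Big\|\sum_wh_b(w)V_w\Big\|^2\le\|h\|_\op^2\sum_w\|V_w\|^2\;.
\end{equation}

For (c) we reduce to two particles by taking the square root of the pair
density, in the spirit of \cite{ho}. Let
$B=\sum_{\{x,y\}}\|a_xa_yU\|z_xz_y$. Applying (a) to $a_wU$, for
$w\notin b$, we get
$\|\partial_bB\|^2\le\sum_w\|a_w\partial_bU\|^2\le n\|\partial_bU\|^2$.
Thus $\mc E(B)\le n\mc E(U)$. Lemma \ref{l71} provides a function
$\Gamma$ on pairs such that $0<\Gamma\le Cg_N$ and
$\mf D\Gamma(x,y)\ge\one\{x\sim y\}$. With $i,j$ ranging over pairs,
\[
\mc E(B)-\sum_i\frac{(\mf D\Gamma)_i}{\Gamma_i}B_i^2\;=\;
-\frac12\sum_{i\ne j}\mf D_{ij}\Gamma_i\Gamma_j
\Big(\frac{B_i}{\Gamma_i}-\frac{B_j}{\Gamma_j}\Big)^2\;\ge\;0\;,
\]
and (c) follows.
\end{proof}

We now write the classical closed equations for the correlation
functions in this language. Since $\zeta_b^2=-2z_xz_y$ and
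$\zeta_b^3=0$, for all $h,U\in\mc A$ we have
\begin{equation}
\label{alg}
e^{\zeta_bh}\tau_bU-U\;=\;-\zeta_b\partial_bU+\zeta_bhU
+z_xz_y\{2h\,\partial_bU-h^2U\}\;.
\end{equation}
Let $\Pi(\eta)=\prod_{x\in\Lambda}\{1+z_x(\eta(x)-\rho_x)\}$. As
$z_x^2=0$, an exchange across an inner bond turns $\Pi$ into
$(1+\delta_bz_x)(1-\delta_bz_y)\tau_b\Pi=e^{\delta_b\zeta_b}\tau_b\Pi$.
A bond with one end in $\Lambda$ resamples that end at rate one, with the
density of the other end. The mean of $\Pi$ after this move is given by
the same formula. By harmonicity $\sum_b\delta_b\zeta_b=0$, and
therefore
\begin{equation}
\label{LPi}
L_N\Pi=\sum_b\{e^{\delta_b\zeta_b}\tau_b\Pi-\Pi\}
=-\mf D\Pi+\sum_{b=(x,y)}z_xz_y\{2\delta_b\partial_b\Pi-\delta_b^2\Pi\}\;.
\end{equation}
Comparing coefficients, we see that $L_N$ lowers the degree of a function
by at most two. By stationarity, both expressions on the right vanish when
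$\Pi$ is replaced by $P=E_{\mu^N}[\Pi]$.

Let $\varphi(x,y)=\sqrt{\chi_x\chi_y}\,K_N(x,y)$, extended by zero
outside $\Lambda^2$, and $\Phi=\sum_{\{x,y\}}\varphi(x,y)z_xz_y$. Then
$P^{(0)}=1$, $P^{(1)}=0$ and $P^{(2)}=-\Phi$. In degree two the
stationary equation reads
\begin{equation}
\label{two}
\mf D\Phi\;=\;\sum_b\zeta_b\ell_b\;=\;\sum_{b=(x,y)}\delta_b^2z_xz_y\;,
\end{equation}
where
\[
\ell_b\;=\;\partial_b\Phi\;=\;
\sum_{w\ne x,y}\{\varphi(x,w)-\varphi(y,w)\}z_w\;.
\]

Define $Q=e^\Phi P$, so that $Q^{(0)}=1$ and $Q^{(1)}=Q^{(2)}=0$. Since
$\tau_b$ is a homomorphism,
$\tau_bP=e^{-\Phi}e^{\zeta_b\ell_b}\tau_bQ$. The stationary equation
becomes $\sum_b\{e^{\zeta_b(\delta_b+\ell_b)}\tau_bQ-Q\}=0$. Expand it by
\eqref{alg}. The terms $\delta_b^2z_xz_yQ$ cancel by \eqref{two}, and we
are left with
\begin{equation}
\label{dress}
\mf DQ\;=\;\sum_{b=(x,y)\text{ inner}}z_xz_y\big\{
2(\delta_b+\ell_b)\,\partial_bQ-(2\delta_b\ell_b+\ell_b^2)\,Q\big\}\;.
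\end{equation}

\begin{proposition}
\label{p42}
Let $d\le3$, assume {\rm(G)}, and set $M=\lceil N^{2d/5}\rceil$. For $N$
large and all $n\le M$,
$\|f_N^{(n)}-W_N^{(n)}\|\le C\varepsilon_N\lambda_1^n$.
\end{proposition}

\begin{proof}
Regard $\ell$ as a matrix indexed by bonds and sites, and let
$s_N=N^{-\max\{d,2\}}$. We claim that
\begin{equation}
\label{ell}
\|\ell\|_\HS^2\le\frac{Cm_N}{N^2}\;,\qquad
\max_b\|\ell_b\|^2\le Cs_N\;,\qquad
\|\ell\|_\op^2\le\frac{C\log N}{N^2}\;.
\end{equation}
By \eqref{two},
$\|\ell\|_\HS^2=\mc E(\Phi)=\sum_{b=(x,y)}\delta_b^2\varphi(x,y)$, so the
first bound follows from Proposition \ref{p72}(a). It implies the second
for $d=1$ and the third for $d\le2$. For $d=2,3$ the second follows from
Proposition \ref{p72}(c). For $d=3$ the third follows from Proposition
\ref{p72}(d). Indeed, $-\ell$ differs from the matrix $\nabla\varphi$
considered there only at the entries $(b,w)$ with $w\in b$, and there by
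$O(N^{-2})$.

Let $E_n=\mc E(Q^{(n)})$ and $X_n=\sum_b\|\ell_bQ^{(n)}\|^2$, both zero
for $n<0$. Take the scalar product of \eqref{dress} with $Q^{(n)}$. This
gives $E_n=\sum_b\<a_xa_yQ^{(n)},R_b\>$, where
\[
R_b=2\delta_b\partial_bQ^{(n-1)}+2\ell_b\partial_bQ^{(n-2)}
-2\delta_b\ell_bQ^{(n-3)}-\ell_b^2Q^{(n-4)}\;.
\]
By Schwarz inequality, Lemma \ref{l41}(c), \eqref{prod} and \eqref{ell},
\begin{equation}
\label{rec}
E_n\;\le\;Cng_N\big\{N^{-2}(E_{n-1}+X_{n-3})
+ns_N(E_{n-2}+X_{n-4})\big\}\;.
\end{equation}
We have $E_1=E_2=X_1=X_2=0$ and $X_0\le Cm_NN^{-2}$. Hence
$E_3+E_4\le Cg_Nm_NN^{-4}=C\varepsilon_N^2N^{-2}$.

For $k\ge1$, Lemma \ref{l41}(a),(b) and \eqref{ell} give
$X_k\le C(m_N/k+\log N)E_k$. Since $m_N\le CM$, for $5\le n\le M$ we
obtain from \eqref{rec} that
\[
E_n\le\omega_N\max_{1\le i\le4}E_{n-i}\;,\qquad
\omega_N=Cg_N(N^{-2}+Ms_N)M\log N\;.
\]
Up to logarithms, $\omega_N$ is of order $N^{-1/5}$, $N^{-2/5}$,
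$N^{-3/5}$ for $d=1,2,3$, so it tends to zero. By induction and Lemma
\ref{l41}(a), for $N$ large,
\[
\|Q^{(k)}\|^2\;\le\;N^2E_k\;\le\;
C\varepsilon_N^2\,\omega_N^{\lfloor(k-1)/4\rfloor}\;,
\qquad 3\le k\le M\;.
\]

The automorphism $z_x\mapsto z_x/\sqrt{\chi_x}$ sends $P$ to $f_N$ and
$e^{-\Phi}$ to $W_N$. It sends $Q$ to some $\tilde Q$ with
$\|\tilde Q^{(k)}\|\le C^k\|Q^{(k)}\|$. Thus $f_N=W_N\tilde Q$, and by
\eqref{undress}
\[
\|f_N^{(n)}-W_N^{(n)}\|\;\le\;
C\lambda_1^n\sum_{k=3}^n(CR)^k\|Q^{(k)}\|\;.
\]
Since $\omega_N\to0$, the last sum is at most $C\varepsilon_N$.
\end{proof}

\section{Correlations of high order}
\label{sec5}

In this section $d\le3$ and (G) is in force. Products are now pointwise
products of functions. The quantities $\mc E(U)$, $\mc N(U)$, $a_xU$ and
$\partial_bU$ are defined through the identification of Section
\ref{sec4}. The averaging by flows in the next proof is borrowed from
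\cite{jm}.

\begin{proposition}
\label{p51}
For $N$ large and every $U\in L^2(\nu^N)$,
\[
\<U,-L_NU\>\;\ge\;c\,\mc E(U)\;-\;Cm_NN^{-2}\|U\|^2\;.
\]
\end{proposition}

\begin{proof}
Extend $\nu^N$ to the product measure with profile $\rho$ on
$\{0,1\}^{\bb G_N}$, and write $E$ for its expectation. Then $\xi_x$ is
defined for every site, while $U$ depends only on the sites of $\Lambda$.
We have $\xi_x^2=1+\gamma_x\xi_x$, where
$\gamma_x=(1-2\rho_x)/\sqrt{\chi_x}$ is bounded and varies by $O(1/N)$
across a bond. For a bond $b=(x,y)$ we have
$U=U_0+U_x\xi_x+U_y\xi_y+U_{xy}\xi_x\xi_y$.

\smallskip\noindent\emph{Step 1: the symmetric part of the generator.}
Resampling a site amounts to exchanging it with an exterior neighbor.
Hence $\<U,-L_NU\>=\sum_bE[U(U-U\circ\sigma^b)]$, the sum being over the
bonds which meet $\Lambda$. The image of the product measure under
$\sigma^b$ has density
$(1+\delta_b\xi_x/\sqrt{\chi_x})(1-\delta_b\xi_y/\sqrt{\chi_y})$. We use
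this with the identity $2U(U-V)=(U-V)^2+U^2-V^2$. The terms which involve
an exterior site have mean zero, and the other linear terms cancel by
harmonicity. Therefore
\begin{equation}
\label{sym}
2\<U,-L_NU\>\;=\;\mc D(U)+\sum_{b=(x,y)\text{ inner}}
v_b\,E[U^2\xi_x\xi_y]\;,
\end{equation}
where $\mc D(U)=\sum_b\|U\circ\sigma^b-U\|^2$ and
$v_b=\delta_b^2/\sqrt{\chi_x\chi_y}\in[0,CN^{-2}]$.

The values of $U$ at $(\eta(x),\eta(y))=(1,0)$ and $(0,1)$ differ by
\[
\frac{U_x}{\sqrt{\chi_x}}-\frac{U_y}{\sqrt{\chi_y}}
-\frac{\delta_bU_{xy}}{\sqrt{\chi_x\chi_y}}\;.
\]
Consequently
$\|\partial_bU\|\le C\|U\circ\sigma^b-U\|+CN^{-1}\|a_xU\|$. By Lemma
\ref{l41}(a), $\|a_yU\|\le(1+C/N)\|a_xU\|+C\|U\circ\sigma^b-U\|$.
Iterating along lines in the first direction gives
$\mc N(U)\le CN^2\mc D(U)$, and then
\begin{equation}
\label{ED}
\mc E(U)\;\le\;C\,\mc D(U)\;.
\end{equation}

\smallskip\noindent\emph{Step 2: an estimate on one bond.}
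For a function $h$ on $\bb G_N$ write $\nabla_bh=h(y)-h(x)$ and, if $h$
has finite support, $\xi(h)=\sum_wh(w)\xi_w$. Let
$d_b=\|\partial_bU\|+N^{-1}\|a_yU\|$, so that $\sum_bd_b^2\le C\mc E(U)$.
We claim that
\begin{equation}
\label{bond}
\big|E[U^2\xi(h)\nabla_b\xi]\big|\le
Cd_b\big\{\|\xi(h)U\|+\|h\|\,\|U\|\big\}+C|\nabla_bh|\,\|U\|^2\;,
\end{equation}
where $\|h\|$ is the $\ell^2$ norm.

The average of $U^2\xi_y$ over $\eta(x),\eta(y)$ is
$2(U_0U_y+U_xU_{xy})+\gamma_y(U_y^2+U_{xy}^2)$. That of
$U^2(\xi_x-\xi_y)$ is therefore
\[
(U_x-U_y)\{2U_0-2U_{xy}+\gamma_x(U_x+U_y)\}
+(\gamma_x-\gamma_y)(U_y^2+U_{xy}^2)\;.
\]
It follows that $|E[U^2\xi_y]|\le C\|a_yU\|\,\|U\|$, and that
$|E[U^2Z\nabla_b\xi]|\le Cd_b\|ZU\|$ whenever $Z$ does not depend on
$\eta(x),\eta(y)$. Since
$\xi_y^2-\xi_x^2=\gamma_x\nabla_b\xi+(\gamma_y-\gamma_x)\xi_y$, we also
have $|E[U^2(\xi_y^2-\xi_x^2)]|\le Cd_b\|U\|$. To obtain \eqref{bond},
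decompose
\[
\xi(h)=Z+\tfrac12\{h(x)+h(y)\}(\xi_x+\xi_y)
+\tfrac12\nabla_bh\,\nabla_b\xi
\]
and note that $\|ZU\|\le\|\xi(h)U\|+C\|h\|\,\|U\|$.

\smallskip\noindent\emph{Step 3: completing a square.}
Fix $0<\epsilon\le1/4$ and $N\ge1/\epsilon$; constants will not depend on
$\epsilon$. Let $r=\lceil\epsilon N\rceil$ and
$\mc C=\{0,\dots,r-1\}^d$. Choose a uniform point of $\mc C$, and join
the origin to it by an increasing lattice path which stays within
distance $d$ of the straight segment. Let $\phi(b')$ be the probability
that the path uses the bond $b'$. A bond at distance $j\ge1$ from the
origin can only be used if the endpoint lies in a cone of aperture $C/j$,
so $\phi(b')\le C(1+j)^{1-d}$. Thus $\sum\phi\le Cr$ and
$\sum\phi^2\le Cg_N$.

For an inner bond $b=(x,y)$, let $p_b$ be the uniform probability on
$y+\mc C$ and let $\phi_b$ be the translate of $\phi$ by $y$. Then
$\xi(p_b)-\xi_y=\sum_{b'}\phi_b(b')\nabla_{b'}\xi$. From the identity
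\[
\xi(p_b)^2-\xi_x\xi_y=\xi_x\{\xi(p_b)-\xi_y\}+\xi(p_b)\{\xi(p_b)-\xi_x\}
\]
we obtain
\begin{equation}
\label{square}
\sum_bv_b\xi_x\xi_y\;=\;\sum_bv_b\,\xi(p_b)^2
\;-\;\sum_{b'}\xi(h_{b'})\nabla_{b'}\xi\;,
\end{equation}
where
\[
h_{b'}\;=\;\sum_{b=(x,y)\text{ inner}}v_b\Big\{\phi_b(b')\,\one_{\{x\}}
+\big[\phi_b(b')+\one\{b'=b\}\big]\,p_b\Big\}\;.
\]
The matrix $(\phi_b(b'))$ has row and column sums at most $Cr$, and
squared Hilbert--Schmidt norm at most $CN^dg_N$. The matrices with rows
$\one_{\{x\}}$ and $p_b$ have row and column sums at most $d$. Hence
\[
\|h\|_\op\le C\epsilon N^{-1}\;,\qquad \|h\|_\HS^2\le Cm_NN^{-2}\;.
\]
If $\phi_b(b')\ne0$, both ends of $b'$ lie in $y+\mc C$. This cube does
not contain $x$, and $p_b$ is constant on it. So only the term
$\one\{b'=b\}$ contributes to $\nabla_{b'}h_{b'}$, and
\[
\sum_{b'}|\nabla_{b'}h_{b'}|=r^{-d}\sum_bv_b\le C\epsilon^{-d}N^{-2}\;.
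\]

For $w\in\Lambda$, multiplication by $\xi_w$ corresponds in $\mc A$ to the
operator $z_w+a_w+\gamma_wz_wa_w$. The first term is handled by Lemma
\ref{l41}(b), and the other two by \eqref{vec}. For $w\notin\Lambda$ the
functions $\xi_wU$ are orthogonal, with norm $\|U\|$. Using Lemma
\ref{l41}(a), we get
\[
\sum_{b'}\|\xi(h_{b'})U\|^2\le
C\big\{\|h\|_\HS^2\|U\|^2+\|h\|_\op^2\mc N(U)\big\}
\le C\Big\{\frac{m_N}{N^2}\|U\|^2+\epsilon^2\mc E(U)\Big\}\;.
\]
Multiply \eqref{square} by $U^2$ and take expectations. The first sum on
the right is nonnegative. By \eqref{bond} and Schwarz inequality,
\[
\sum_bv_bE[U^2\xi_x\xi_y]\;\ge\;-C\epsilon\,\mc E(U)
-C\big(\epsilon^{-1}m_N+\epsilon^{-d}\big)N^{-2}\|U\|^2\;.
\]
Since $m_N\ge1$, the proposition follows from \eqref{sym} and \eqref{ED}
on choosing $\epsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1} under {\rm(G)}]
It suffices to consider large $N$. Let $U=\sum_{n>M}f_N^{(n)}$, with $M$
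as in Proposition \ref{p42}. By Lemma \ref{l41}(a),
$\mc E(U)\ge MN^{-2}\|U\|^2$. As $m_N=o(M)$ for $d\le3$, Proposition
\ref{p51} gives $\<U,-L_NU\>\ge N^{-2}\|U\|^2$.

On the other hand, $\<f_N,L_NU\>=0$ by stationarity. The operator $L_N$
lowers the degree by at most two, and its norm on $L^2(\nu^N)$ is at most
$CN^d$. By Proposition \ref{p42} and \eqref{Wb},
\[
\<U,-L_NU\>=\<f_N^{(M-1)}+f_N^{(M)},L_NU\>\le CN^d\lambda_1^M\|U\|\;.
\]
Thus $\|U\|\le CN^{d+2}\lambda_1^M=o(\varepsilon_N)$. The part of $W_N$
of degree larger than $M$ has norm at most $C\lambda^M$. The degrees
$n\le M$ are covered by Proposition \ref{p42}.
\end{proof}

\section{Random permutations}
\label{sec6}

We now prove Theorem \ref{t1} under (S) with $d=1$. By Lemma
\ref{l41}(a), $\mf D$ is invertible in each positive degree. Hence
\eqref{LPi} determines $P$ recursively, and $P^{(n)}$ is
$(\beta-\alpha)^n$ times its value for $\alpha=0$, $\beta=1$; see
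\cite{frs} for general results of this kind. The coefficients of $\xi_A$
in $f_N$ and in $W_N$ are thus obtained from those for $\alpha=0$,
$\beta=1$ on multiplying by $\prod_{x\in A}t_x$, where
$t_x=(\beta-\alpha)\{\chi(x/N)/\chi_x\}^{1/2}$. We have $t_x\le1$,
because
\begin{equation}
\label{chi}
\chi(\bar\rho(u))-(\beta-\alpha)^2\chi(u)
=(1-u)\chi(\alpha)+u\chi(\beta)\ge0\;.
\end{equation}
It is therefore enough to prove the upper bound for $\alpha=0$, $\beta=1$
and $N$ large, which we assume until the last paragraph of this section.

Let $\pi$ be a uniform random permutation of $\{1,\dots,N\}$. It is known
\cite{cw,fe} that $\mu^N$ is the law of $\eta(x)=\one\{\pi(x)\le x\}$,
$1\le x<N$. We recall why. For $x_1<\dots<x_n$ this law gives
\[
E[\eta(x_1)\cdots\eta(x_n)]=\prod_{i=1}^n\frac{x_i-i+1}{N-i+1}\;,
\]
and the formula is consistent with the boundary values $\eta(0)=0$,
$\eta(N)=1$. The generator acts on $\eta(x_1)\cdots\eta(x_n)$ as the
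discrete Laplacian in $(x_1,\dots,x_n)$, with the moves onto occupied
sites suppressed. The right hand side is affine in each variable, so its
full Laplacian vanishes. The two moves suppressed when $x_{i+1}=x_i+1$
contribute a multiple of $(t+1)t+t(t-1)-2t^2=0$, where $t=x_i-i+1$. Hence
the law is stationary.

Let $\mf H$ be the space of real functions on $\{1,\dots,N\}$ with mean
zero, with the norm $\|\psi\|^2=N^{-1}\sum_j\psi(j)^2$. It contains the
unit vectors $\psi_x(j)=(\one\{j\le x\}-x/N)/\sqrt{\chi_x}$. The
$n$-linear form $T_n(u_1,\dots,u_n)=E\prod_iu_i(\pi(i))$ on $\mf H$ is
symmetric, and
\begin{equation}
\label{Tn}
E_{\mu^N}[\xi_A]\;=\;T_n(\psi_x:x\in A)\;,\qquad n=|A|\;.
\end{equation}
Its norm, the supremum over unit vectors, satisfies
\begin{equation}
\label{hn}
\|T_n\|^2\;\le\;C\sqrt n\,\tbinom Nn^{-1}\;,\qquad 1\le n<N\;.
\end{equation}
This is a weak form of an inequality in \cite{hn}, and it has a short
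proof. By Banach's theorem \cite{ban}, the norm of a symmetric
multilinear form on a Hilbert space is its supremum on the diagonal. For
a unit vector $u\in\mf H$, $\binom NnT_n(u,\dots,u)$ is the coefficient
of $s^n$ in $\prod_j(1+su(j))$. By the inequality of arithmetic and
geometric means, $\prod_j|1+su(j)|^2\le(1+|s|^2)^N$ for $s\in\bb C$.
Cauchy's estimate with $|s|^2=n/(N-n)$ bounds the square of the
coefficient by $N^Nn^{-n}(N-n)^{n-N}$. By Stirling's formula this is at
most $C\sqrt n\binom Nn$.

Inequality \eqref{hn} only gives $\|f_N^{(n)}\|^2\le C\sqrt n$. We gain a
geometric factor from the fact that the $\psi_x$ point in different
directions. The next lemma is a uniform version of a result of
\cite{cr}.

\begin{lemma}
\label{l61}
There is $\vartheta<1$ such that $|T(u,v,w)|\le\vartheta\|T\|$ for every
symmetric trilinear form $T$ on a real Hilbert space, and all unit
vectors $u,v,w$ whose Gram determinant is at least $1/25$.
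\end{lemma}

\begin{proof}
We may assume that the space is $\bb R^3$. By compactness, it suffices to
exclude $T(u,v,w)=\|T\|=1$ for linearly independent unit vectors.

Suppose that $T(u,v,w)=\|T\|=1$ for unit vectors such that $u,v$ are not
parallel. The symmetric matrix $T_w=T(\cdot,\cdot,w)$ has norm one, so it
exchanges $u$ and $v$. The normalized vectors $p,m$ proportional to $u+v$
and $u-v$ then satisfy $T(p,p,w)=1=T(m,m,-w)$. This forces
$T(p,p,\cdot)=\<w,\cdot\>=-T(m,m,\cdot)$. In other words, for every $s$,
the form $T(\cdot,\cdot,s)$ has trace zero on the plane spanned by $u,v$.

Now let $u,v,w$ be independent, and apply this observation to the triples
$(p,w,p)$ and $(m,-w,m)$. We find unit vectors $p'\perp p$ in the span of
$p,w$, and $m'\perp m$ in the span of $m,w$, such that $T(p',p',w)=-1$
and $T(m',m',w)=1$. Neither lies in the span of $u,v$. Thus $T_w$ has two
independent eigenvectors $p,m'$ with eigenvalue $1$, and two independent
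eigenvectors $m,p'$ with eigenvalue $-1$. This is impossible in
$\bb R^3$.
\end{proof}

\begin{proposition}
\label{p62}
We have $\|f_N^{(n)}\|\le Ce^{-cn}$ for all $n$.
\end{proposition}

\begin{proof}
For $x<y$, $\<\psi_x,\psi_y\>=r_{xy}:=\{x(N-y)/[y(N-x)]\}^{1/2}$. If
$x<y<w$, then $r_{xw}=r_{xy}r_{yw}$, and the Gram determinant of
$\psi_x,\psi_y,\psi_w$ is $(1-r_{xy}^2)(1-r_{yw}^2)$. Let
$I_i=\{x:2i-1\le7x/N\le2i\}$, $i=1,2,3$. The determinant is at least
$1/25$ on $I_1\times I_2\times I_3$.

By Lemma \ref{l61}, inserting such a triple in a symmetric multilinear
form leaves a symmetric form whose norm is at most $\vartheta$ times the
original one. Hence, by \eqref{Tn},
$|E_{\mu^N}[\xi_A]|\le\|T_n\|\,\vartheta^{\min_i|A\cap I_i|}$. We extend
the sum over $A$ to all subsets of $\{1,\dots,N\}$ of size $n$. By
\eqref{hn} and Maclaurin's inequality, for $n\ge1$,
\[
\|f_N^{(n)}\|^2\le C\sqrt n\sum_{i=1}^3\tbinom Nn^{-1}
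\sum_{|A|=n}\vartheta^{2|A\cap I_i|}
\le C\sqrt n\sum_{i=1}^3\Big\{1-(1-\vartheta^2)\frac{|I_i|}N\Big\}^n\;.
\]
It remains to note that $|I_i|\ge N/8$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1} under {\rm(S)} with $d=1$]
By Proposition \ref{p62} and \eqref{Wb}, the degrees $n>(\log N)^2$
contribute $o(N^{-1/2})$. Let $n\le(\log N)^2$.

The expectation \eqref{Tn} is an average over the injective maps from $A$
to $\{1,\dots,N\}$. M\"obius inversion on the partitions of $A$ gives,
with products taken in $\mc A$,
\[
f_N^{(n)}=c_n\Big[\exp\sum_{k\ge2}\Psi_k\Big]^{(n)},\qquad
\Psi_k=\frac{(-1)^{k-1}(k-1)!}{N^k}\sum_{j=1}^N\sum_{|B|=k}\,
\prod_{x\in B}\psi_x(j)z_x\;,
\]
where $c_n=N^n(N-n)!/N!=1+O(n^2/N)$. Blocks of size one do not appear
because the $\psi_x$ have mean zero. The case $n=2$ shows that
$\Psi_2=(1-1/N)W_N^{(2)}$. Next,
\[
\sum_x\psi_x(j)^2=\sum_{x\ge j}\frac{N-x}x+\sum_{x<j}\frac x{N-x}
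\le N\Big\{2+\log\frac Nj+\log\frac N{N+1-j}\Big\}\;,
\]
and therefore
\[
\|\Psi_k\|\le\frac{(k-1)!}{N^k}\sum_j
\Big(\sum_x\psi_x(j)^2\Big)^{k/2}\le(Ck^2)^kN^{1-k/2}\;.
\]
Let $V=\exp\sum_{k\ge3}\Psi_k$. An integer $k$ has at most $2^k$
compositions, and $1-k/2\le-k/6$ for $k\ge3$. So \eqref{prod} yields
$\|V^{(k)}\|\le(Ck^3N^{-1/6})^k$. As $n\le(\log N)^2$, this gives
$\sum_{k=3}^nR^k\|V^{(k)}\|\le CN^{-1/2}$. Since
\[
f_N^{(n)}=c_n\sum_{k=0}^n(1-1/N)^{(n-k)/2}\,W_N^{(n-k)}V^{(k)}\;,
\]
we obtain from \eqref{undress} that
$\|f_N^{(n)}-W_N^{(n)}\|\le C\lambda_1^n(n^2/N+N^{-1/2})$. Summing over
$n$ proves the upper bound.

For the lower bound, let $\alpha<\beta$ be arbitrary and note that
$W_N^{(3)}=0$. The formula for $\Psi_3$ gives, for $x<y<w$ and in
agreement with \cite[(2.5)]{dls},
\[
E_{\mu^N}[\xi_x\xi_y\xi_w]=\frac{2(\beta-\alpha)^3}{(N-1)(N-2)}\,
\frac{(x/N)(1-2y/N)(1-w/N)}{\sqrt{\chi_x\chi_y\chi_w}}\;.
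\]
Hence $\|f_N-W_N\|^2\ge\|f_N^{(3)}\|^2\ge c/N$ for large $N$.
\end{proof}

\section{Discrete Poisson equation}
\label{sec7}

It remains to estimate the two point function. From the previous
sections we use only \eqref{two}, \eqref{chi} and Lemma \ref{l41}(a). The
dimension is arbitrary unless stated otherwise. For distinct
$x,y\in\Lambda$, equation \eqref{two} reads
\begin{equation}
\label{poisson}
\begin{split}
\mf D\varphi(x,y)&=\sum_{x'\sim x,\,x'\ne y}\{\varphi(x,y)-\varphi(x',y)\}
+\sum_{y'\sim y,\,y'\ne x}\{\varphi(x,y)-\varphi(x,y')\}\\
&=(\rho_y-\rho_x)^2\,\one\{x\sim y\}\;.
\end{split}
\end{equation}
On pairs, $\mf D$ is positive definite with nonpositive off-diagonal
entries. Its inverse therefore has nonnegative entries.

\begin{lemma}
\label{l71}
There is a function $\Gamma$ on the pairs of distinct sites of $\Lambda$
such that $0<\Gamma\le Cg_N$ and $\mf D\Gamma(x,y)\ge\one\{x\sim y\}$. If
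$d\le3$, then also $\sum_y\Gamma(x,y)^2\le CN^{4-d}$.
\end{lemma}

\begin{proof}
Let $\mc G$ be the Dirichlet Green function of the cylinder
$\{w\in\bb G_N:|w_1|<N\}$ with pole at $0$. It is even, positive in the
cylinder and maximal at $0$. The trigonometric orthonormal eigenfunctions
of the cylinder are bounded by $CN^{-d/2}$. They are indexed by distinct
nonzero $j\in\bb Z^d$ with $|j|\le CN$, and the eigenvalues are at least
$c|j|^2/N^2$. Hence
\[
\mc G(0)\le CN^{2-d}\sum_j|j|^{-2}\le Cg_N\;,\qquad
\sum_w\mc G(w)^2\le CN^{4-d}\sum_j|j|^{-4}\;,
\]
and the last sum is bounded if $d\le3$.

The function $\mc G(0)-\mc G$ is nonnegative and harmonic away from $0$,
and its values at the neighbors of $0$ add up to one. These values are
equal if $d=1$. If $d\ge2$ they are comparable, because two neighbors of
$0$ are joined by a path of at most four steps which avoids $0$. So
$\mc G(0)-\mc G(w)\ge c$ for $w\sim0$.

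Apply $\mf D$ to the function $\mc G(y-x)$. Replacing its values outside
$\Lambda^2$ by zero can only increase the result, which is thus at least
$2\{\mc G(0)-\mc G(y-x)\}\one\{x\sim y\}$. A multiple of this function
has the required properties.
\end{proof}

Let $\nabla$ be the gradient, from functions on $\Lambda$ extended by
zero to functions on bonds, and let $D=\nabla^*\nabla\ge N^{-2}$. Regard
$\varphi$ as a symmetric matrix with zero diagonal. Restoring the
suppressed terms in \eqref{poisson} and computing the diagonal entries,
we find
\begin{equation}
\label{lyap}
D\varphi+\varphi D=J-2\nabla^*B\nabla\;,\qquad
\varphi=\int_0^\infty e^{-tD}(J-2\nabla^*B\nabla)e^{-tD}\,dt\;.
\end{equation}
Here $J(x,y)=(\rho_y-\rho_x)^2\one\{x\sim y\}$, and $B$ is the diagonal
matrix with entry $\varphi(x,y)$ at the bond $(x,y)$.

\begin{proposition}
\label{p72}
Assume {\rm(G)}. Then
\begin{itemize}
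\item[(a)] $0\le\varphi(x,y)\le Cg_NN^{-2}$;
\item[(b)] $\|K_N\|_\op\le(1-2\kappa)^2$;
\item[(c)] $\sum_y\varphi(x,y)^2\le CN^{-d}$ if $d\le3$;
\item[(d)] $\|\nabla\varphi\|_\op\le Cg_N/N$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{poisson} and Lemma \ref{l71}, $0\le\varphi\le CN^{-2}\Gamma$.
This proves (a) and (c).

Let $s(x)=\sum_y\varphi(x,y)$, and sum \eqref{poisson} over
$y\in\Lambda\setminus\{x\}$. In the second sum all terms cancel except
those with $y'\notin\Lambda$, which are nonnegative. Since $\rho$ is
harmonic, for $x\in\Lambda$ we get
\[
\sum_{x'\sim x}\{s(x)-s(x')\}\le\sum_{x'\sim x}(\rho_{x'}-\rho_x)^2
=\sum_{x'\sim x}(\chi_x-\chi_{x'})\;.
\]
By the maximum principle, $\chi_x-s(x)\ge\kappa(1-\kappa)$. As
$\chi_x\le1/4$, this gives $s(x)\le(1-2\kappa)^2\chi_x$. Schur's test with
the weights $\sqrt{\chi_x}$ proves (b).

By (a), $\|J-2\nabla^*B\nabla\|_\op\le Cg_NN^{-2}$. Since
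$\|\nabla e^{-tD}\|_\op\le t^{-1/2}$ and
$\|e^{-tD}\|_\op\le e^{-t/N^2}$, part (d) follows from \eqref{lyap}.
\end{proof}

This proves \eqref{Kb} under (G). Under (S) with $d=1$ the solution of
\eqref{poisson} is explicit \cite{s}:
\begin{equation}
\label{expl}
\varphi(x,y)=\frac{(\beta-\alpha)^2}{N-1}\,\frac xN\Big(1-\frac yN\Big)\;,
\qquad x<y\;.
\end{equation}
By \eqref{chi}, $0\le K_N(x,y)\le1/(N-1)$ and
\[
\sum_y\varphi(x,y)=(\beta-\alpha)^2\chi(x/N)\,\frac{N-2}{2(N-1)}
\le\frac{\chi_x}2\;.
\]
So \eqref{Kb} holds in this case too, with $\theta=1/2$.

\begin{lemma}
\label{l73}
Assume {\rm(S)}. If $d\le3$, then $\|\tilde K_N-K\|_\HS\to0$. For large
$N$, $\|K_N\|_\HS^2$ is at least $c\log N$ if $d=4$, and at least
$cN^{d-4}$ if $d\ge5$.
\end{lemma}

\begin{proof}
For $d=1$ the kernels $\tilde K_N$ are uniformly bounded, and converge
almost everywhere by \eqref{expl}. Let $d\ge2$. Then
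$J=(\beta-\alpha)^2N^{-2}(2-D_1)$, where $D_1$ is the part of $D$ which
acts in the first direction. It commutes with $D$, and $0\le D_1\le D$.
The contribution of $J$ to the integral in \eqref{lyap} is thus
$(\beta-\alpha)^2N^{-2}(D^{-1}-D_1D^{-1}/2)$. By Proposition
\ref{p72}(a), $0\le\nabla^*B\nabla\le Cg_NN^{-2}D$ as quadratic forms.
Therefore
\begin{equation}
\label{green}
\big\|\varphi-(\beta-\alpha)^2(N^2D)^{-1}\big\|_\op\le Cg_NN^{-2}\;.
\end{equation}

The eigenvectors of $N^2D$ are the restrictions to the lattice of the
trigonometric eigenfunctions of $-\Delta$. The eigenvalue with frequency
$j$ lies between $c|j|^2$ and $C|j|^2$, and for fixed $j$ it converges to
the corresponding eigenvalue of $-\Delta$.

If $d\le3$, then $\sum|j|^{-4}<\infty$. Hence $(N^2D)^{-1}$, acting on
step functions, converges to $(-\Delta)^{-1}$ in Hilbert--Schmidt norm.
The difference in \eqref{green} has Hilbert--Schmidt norm at most
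$Cg_NN^{d/2-2}\to0$, and the weights $\chi_x^{-1/2}$ converge uniformly.
This proves the first claim.

If $d\ge4$, then by \eqref{green} the diagonal entry of $\varphi$ at
frequency $j$, in the eigenbasis of $D$, is at least $c|j|^{-2}$ whenever
$|j|\le cN$. Summing the squares, and using
$\|K_N\|_\HS\ge\|\varphi\|_\HS$, we obtain the second claim.
\end{proof}

\end{document}
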